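\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Qstn}[Thm]{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{section}

\title{An analytic obstruction to smoothing Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

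\begin{document}

\begin{abstract}
In every dimension $n\ge8$ we exhibit an Alexandrov space that is not a limit
of Riemannian $n$-manifolds with a common lower bound on sectional curvature,
although the space and all its iterated spaces of directions are bi-Lipschitz
to round spheres. We also construct an Alexandrov metric on $S^8$ that can be
smoothed near each point, but not globally. Smoothability is therefore not a
local property.

The obstruction is a real-valued refinement $\bar\mu$ of the Eells--Kuiper
invariant, defined by $\eta$-invariants and evaluated on a hypersurface around
the singular set. We prove that it survives Gromov--Hausdorff approximation.
In our examples the Eells--Kuiper invariant itself vanishes, while $\bar\mu$
is a non-zero integer.
\end{abstract}

\maketitle

Gromov--Hausdorff limits of closed Riemannian manifolds with a common lower
bound on sectional curvature are Alexandrov spaces~\cite{BGP}. A basic problem
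of the theory is to decide which spaces arise in this way without collapse.
Call a compact $n$-dimensional Alexandrov space $X$ \emph{smoothable} if it is
a limit of closed Riemannian $n$-manifolds with $\sec\ge\kappa$, for some
$\kappa\in\R$. By Perelman's stability theorem~\cite{Kap07}, a smoothable space
is homeomorphic to a smooth manifold. Kapovitch~\cite{Kap02} proved that its
spaces of directions are again smoothable, and that all its iterated spaces of
directions are homeomorphic to spheres. Given a space that passes these tests,
one can ask whether it must be smoothable
\begin{enumerate}
\item\label{Q1} without further assumptions;
\item\label{Q2} if its singular points are isolated, and the spaces of
directions there are Riemannian manifolds diffeomorphic to the standard sphere;
\item\label{Q3} if it is \emph{locally smoothable}, meaning that every point
has a neighbourhood isometric to an open subset of a smoothable space.
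\end{enumerate}
Non-negatively curved polyhedral $3$-manifolds are known to be
smoothable~\cite{LMPS}. In general, we are not aware of any obstruction in the
literature beyond those of Perelman and Kapovitch. We show that all three
questions have a negative answer.

The method parallels the work of Crowley, Goette and Nordstr\"om on
$G_2$-manifolds \cite{CGN}. They use $\eta$-invariants to lift a
$\Z/48$-valued coboundary invariant to the integers. The lift cannot jump,
because the geometry controls the kernel of the Dirac operator, and so it
separates metrics that the finite invariant does not. Here the finite
invariant is that of Eells and Kuiper~\cite{EK}, which decides whether a
homotopy $7$-sphere bounds a smooth disc. Its lift $\bar\mu(N,h)\in\R$ is
defined for metrics $h$ of positive scalar curvature, see
Definition~\ref{def:mu}. Up to sign it is the invariant of Kreck and
Stolz~\cite{KS}. The main difficulty is that $\bar\mu$ is built from spectra
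and curvature forms, whereas a smoothing converges only in the
Gromov--Hausdorff sense. Our main result overcomes this.

\begin{Thm}\label{Thm:main}
Let $X$ be an $8$-dimensional limit of closed Riemannian $8$-manifolds with
$\sec\ge-1$. Let $K\subset X$ be a compact orientable domain with
$H^2(K;\Z/2)=0$ and $H^4(K;\R)=0$. Assume that $X$ is a smooth Riemannian
manifold near $N=\partial K$, that $N$ is a smooth hypersurface with
$H^3(N;\R)=0$, and that its principal curvatures satisfy
\[
 \sum_a\kappa_a>8\qquad\text{and}\qquad\sum_{a\ne b}\kappa_a\kappa_b>42\;.
\]
Then the induced metric $h$ has positive scalar curvature, and
$\bar\mu(N,h)=0$ for some spin structure on $N$.
\end{Thm}

\begin{Cor}\label{Cor:susp}
Let $(\Sigma,h)$ be a homotopy $7$-sphere with $\sec\ge1$. If its spherical
suspension is smoothable, then $\bar\mu(\Sigma,h)=0$.
\end{Cor}

He, Liu and Yau~\cite{HLY} recently found metrics of positive sectional
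curvature on all exotic $7$-spheres. Their suspensions already settle
Question~\ref{Q1}, and for this the reduction of $\bar\mu$ modulo $\Z$ is
enough. For Questions~\ref{Q2} and~\ref{Q3} the lift is essential.

\begin{Thm}\label{Thm:isolated}
For every $n\ge8$ there is an $n$-dimensional Alexandrov space of curvature
$\ge1$ that is not smoothable, although it and all its iterated spaces of
directions are bi-Lipschitz to round spheres. For $n=8$ it is a smooth
Riemannian manifold away from two points, where the space of directions is a
Riemannian manifold diffeomorphic to the standard $S^7$.
\end{Thm}

The spaces in Theorem~\ref{Thm:isolated} cannot be smoothed even near their
worst singular points. The next theorem shows that no list of local
conditions, combined with the homeomorphism type, can characterise
smoothability.

\begin{Thm}\label{Thm:local}
There is an Alexandrov space that is bi-Lipschitz to the round $S^8$, is a
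smooth Riemannian manifold away from a circle, and is locally smoothable, but
is not smoothable.
\end{Thm}

The closest precedent known to us concerns scalar curvature. Cecchini, Frenck
and Zeidler~\cite{CFZ} use index theory to produce point singularities that
cannot be removed within non-negative scalar curvature. In our setting the
approximating manifolds are not assumed to agree with the limit anywhere, and
their lower curvature bound may be arbitrarily negative. The positively curved
metrics that we need come from the construction of~\cite{HLY}, which was
extended to general representations by Galaz-Garc\'\i a~\cite{GG}. We reprove
it in an equivariant form with parameters.

Our examples are not polyhedral, and we prove nothing in dimensions below~$8$.
Nor do we treat collapsing sequences, for which see~\cite{Kap05}.

\begin{Qstn}
Are the spaces of Theorems~\ref{Thm:isolated} and~\ref{Thm:local} limits of
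manifolds of some higher dimension with a common lower curvature bound?
\end{Qstn}

The paper is arranged as follows. Section~\ref{sec:inv} introduces $\bar\mu$.
Section~\ref{sec:pos} constructs a positively curved metric on $S^7$ and a loop
of such metrics on $S^6$ on which $\bar\mu$ does not vanish. The examples in
Theorems~\ref{Thm:isolated} and~\ref{Thm:local} are given in
Section~\ref{sec:ex}. In Section~\ref{sec:lift} we lift hypersurfaces from a
limit space to the approximating manifolds, and in Section~\ref{sec:dirac} we
study the Dirac operator on the domains they bound and prove
Theorem~\ref{Thm:main}.

Throughout, $G=Sp(1)$, and $Q$ is its bi-invariant metric of curvature~$1$.
Second fundamental forms are positive on the boundary of a Euclidean ball.
We write $\Rc(w)=\langle R(X,Y)Y,X\rangle$ for a decomposable bivector
$w=X\wedge Y$.

\section{The refined Eells--Kuiper invariant}\label{sec:inv}

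\subsection{An intrinsic formula}
Let $N$ be a closed spin $7$-manifold with $H^3(N;\R)=0$, and hence
$H^4(N;\R)=0$. If $W$ is a compact spin manifold with boundary $N$, then
$H^4(W,N;\R)\cong H^4(W;\R)$, so we may put
\[
 \mu(W)=\frac{p_1^2[W]-4\sign(W)}{896}\;.
\]
The class of $\mu(W)$ modulo $\Z$ is the Eells--Kuiper invariant of $N$. It
distinguishes the elements of the group $\Theta_7\cong\Z/28$ of homotopy
$7$-spheres~\cite{EK}.

\begin{dfn}[cf.~\cite{KS}]\label{def:mu}
Let $h$ be a metric of positive scalar curvature on $N$, with spin Dirac
operator $D$ and odd signature operator $B$. Choose a $3$-form $q$ such that
$dq$ is the Pontrjagin form $p_1(h)$, and put
\[
 \bar\mu(N,h)=\frac12\,\eta(D)+\frac1{224}\,\eta(B)
 -\frac1{896}\int_Nq\wedge p_1(h)\;.
\]
\end{dfn}

\begin{prop}\label{prop:aps}
Give $W$ any metric that induces $h$ on $N$, and let $\ind D_W^+$ be the index
under Atiyah--Patodi--Singer (APS) boundary conditions. Then
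\[
 \bar\mu(N,h)=\mu(W)-\ind D_W^+\;.
\]
In particular, $\bar\mu$ is invariant under scaling, and constant along paths
of metrics of positive scalar curvature.
\end{prop}

\begin{proof}
The operator $D$ is invertible by the Lichnerowicz formula. Deforming the
metric on $W$ with $h$ fixed does not change the index~\cite{BB}, so we may
assume a product collar. The formula then follows from the index theorems for
the Dirac and signature operators~\cite{APS}, because
$\widehat A_2+\frac1{224}L_2=\frac1{896}p_1^2$ and
$\int_Wp_1(\nabla)^2=p_1^2[W]+\int_Nq\wedge p_1(h)$.
Every spin $7$-manifold bounds. Along a path of metrics with $D$ invertible,
the boundary condition varies continuously, so the index is constant.
\end{proof}

\subsection{Uniform convergence}

\begin{prop}\label{prop:C0}
Let $h$ have positive scalar curvature. There is $\delta>0$ such that every
smooth metric $h'$ of positive scalar curvature with $\|h'-h\|_{C^0}<\delta$ is
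joined to $h$ by a path of such metrics. Hence $\bar\mu(N,h')=\bar\mu(N,h)$.
\end{prop}

\begin{proof}
Let $h_i\to h$ uniformly, with $h_i$ smooth and $\scal(h_i)>0$. We use the
stability of Ricci--DeTurck flow under $C^0$-perturbations
(\cite{Simon,KL}, and \cite[Section~3]{BG} for closed manifolds). It provides
$T>0$ such that, for large $i$, the flows $h_i(t)$ exist on $[0,T]$, and
$h_i(T)$ converges smoothly to the metric $h(T)$ obtained from $h$. Up to
diffeomorphisms these flows are Ricci flows, so they preserve positive scalar
curvature. For large $i$, the segment from $h_i(T)$ to $h(T)$ has positive
scalar curvature as well.
\end{proof}

\subsection{Metrics with \texorpdfstring{$Sp(1)$}{Sp(1)}-symmetry}
The next result is our means of computing $\bar\mu$. It is a version of the
theorem of Lawson and Yau~\cite{LY}, proved by Cheeger deformation as
in~\cite{CSS}.

\begin{prop}\label{prop:cheeger}
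Let $G$ act non-trivially on a compact connected spin manifold $W$ with
boundary $N$, and let $h$ be an invariant metric on $N$. Suppose that for some
$\eps\ge0$ we have $\sec\ge-\eps$, and that at each point some $2$-plane
orthogonal to the orbit has $\sec>20\eps$. Then $\scal(h)>0$ and
$\bar\mu(N,h)=\mu(W)$.
\end{prop}

\begin{proof}
Extend $h$ to an invariant metric $g$ with a product collar. Let $g_\tau$ be
the quotient metric on $W=(W\times G)/G$ obtained from $g+\tau^{-1}Q$. It has a
product collar, and its boundary metric $h_\tau$ tends to $h$ as $\tau\to0$.
By O'Neill's formula every $h_\tau$ satisfies the two curvature hypotheses, so
$\scal(h_\tau)>0$. By Proposition~\ref{prop:aps} and the Lichnerowicz formula,
it suffices to prove $\scal(g_\tau)>0$ for large $\tau$. The sectional
curvatures of $g_\tau$ are bounded below independently of $\tau$. So it is
enough to find, at each point, one plane of curvature at least $c\tau-C$.

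Let $K\colon\mathfrak g\to T_xW$ be given by the Killing fields $K_\xi$, with
singular values $\ell_1\ge\ell_2\ge\ell_3$ and corresponding orthonormal basis
$e_1,e_2,e_3$ of $\mathfrak g$. As $K_{e_1}=\pm\frac12[K_{e_2},K_{e_3}]$, we
have $\ell_1\le C\ell_2$. A non-zero Killing field has nowhere vanishing
$1$-jet. So there is $c_0\in(0,1)$ such that, wherever $\ell_1$ is small enough,
$|\langle\nabla_XK_\xi,Y\rangle|\ge c_0$ for some unit $\xi$ and orthonormal
$X,Y$. The horizontal vectors at $(x,1)$ are $\tilde X=(X,-\tau K^*X)$.

If $\tau\ell_1^2\ge c_0/2$, take the horizontal plane over $K_{e_1},K_{e_2}$.
Its projection to $(G,\tau^{-1}Q)$ has area bounded below, so its curvature is
at least $c\tau-C$. If $\tau\ell_1^2<c_0/2$, take $\xi,X,Y$ as above. The
$1$-form $\vartheta$ dual to the vertical field $(K_\xi,\xi)$ satisfies
\[
 |d\vartheta(\tilde X,\tilde Y)|\ge2c_0-2\tau\ell_1^2\ge c_0\;,\qquad
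 |\vartheta|^2\le2/\tau\;.
\]
Since $|\tilde X|^2,|\tilde Y|^2\le2$, the bracket term in O'Neill's formula
is at least $c\tau$.
\end{proof}

\section{Positively Curved Twisted Spheres}\label{sec:pos}

\subsection{Star bundles}
Let $V$ be one of the representations $V_6=\im\HH\oplus\im\HH$ and
$V_7=\R\oplus V_6$, on which $G$ acts by conjugation. Then
$|\xi\cdot x|\le2|\xi||x|$ for $\xi\in\mathfrak g$. Let $\theta\colon S(V)\to G$
be smooth and \emph{equivariant}, that is, $\theta(qx)=q\theta(x)q^{-1}$. Glue
two copies of $D(V)\times G$ by $(x,a)\sim(x,\theta(x)a)$ to form a principal
bundle $P_\theta$ over $S(V\oplus\R)$. The \emph{star action}
$q\star(x,a)=(qx,qa)$ is free and commutes with the principal action. Hence
$\Sigma_\theta=P_\theta/\star$ is a $G$-manifold, see~\cite{DPR,HLY}.

In the coordinate $y=a^{-1}x$, the manifold $\Sigma_\theta$ consists of two
linear $G$-discs glued by $\sigma_\theta(y)=\theta(y)^{-1}y$. Equivariance gives
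$\theta\circ\sigma_\theta=\theta$, so $\sigma_{\theta^n}=\sigma_\theta^n$. Thus
$\Sigma_{\theta^n}$ is the equivariant connected sum of $n$ copies of
$\Sigma_\theta$.

The first column makes $Sp(2)$ a principal bundle over $S^7=S(V_7\oplus\R)$,
with the commuting free action $q\star A=qA\diag(\bar q,1)$. Over a fixed pole,
this action is left multiplication in a suitable trivialisation of the fibre.
Radial parallel transport for an invariant connection therefore shows that
$Sp(2)\cong P_b$ for some equivariant $b\colon S(V_7)\to G$. So $\Sigma_b$ is
the Gromoll--Meyer sphere. It bounds
\[
 W_1=Sp(2)\times_{G\times G}D^4\;,
\]
where $(q_1,q_2)$ acts by $A\mapsto q_1A\diag(\bar q_2,1)$ and
$x\mapsto q_1x\bar q_2$. The principal action extends to $W_1$. By~\cite{GM},
$W_1$ is Milnor's disc bundle over $S^4$ with Euler number $\pm1$ and
$p_1=\pm6$. We orient it so that
\begin{equation}\label{eq:W1}
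 \mu(W_1)=\frac{36-4}{896}=\frac1{28}\;.
\end{equation}

\subsection{The gluing construction}
Apart from the statements about symmetry and parameters, the following lemma
is a case of~\cite[Theorem~A]{RW}.

\begin{lem}\label{lem:glue}
Suppose that two compact manifolds with $\sec>0$ are glued by an isometry of
their boundaries, and that the sum $\Delta$ of the second fundamental forms is
positive definite. Then the union has a smooth metric with $\sec>0$. It can be
chosen invariant under all isometries that preserve the two pieces, and to vary
smoothly in compact families.
\end{lem}

\begin{proof}
Near the seam the metric is $dt^2+h(t)$, where $h'$ jumps by $-2\Delta$ at
$t=0$. Let $\rho$ be an even bump function of integral $1$, supported in
$[-1,1]$ and non-increasing on $[0,1]$. Put
$\rho_\delta(t)=\rho(t/\delta)/\delta$, $h_\delta=h*\rho_\delta$ and
$\chi(t)=\int_{-\infty}^t\rho_\delta$. Then $\chi(1-\chi)\le\delta\rho_\delta$.
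For $|t|\le\delta$ we have, up to terms that are $O(\delta)$ together with their
tangential derivatives,
\[
 h_\delta=h(0)\;,\quad h_\delta'=\chi h'(0^+)+(1-\chi)h'(0^-)\;,\quad
 h_\delta''=\chi h''(0^+)+(1-\chi)h''(0^-)-2\rho_\delta\Delta\;.
\]
Write a unit decomposable bivector as $w=\partial_t\wedge Z+\gamma$, with
$\gamma$ tangential and decomposable. Let $\Rc_\pm$ be the curvatures of the two
pieces at the seam. The Gauss, Codazzi and Riccati equations give
\[
 \Rc_\delta(w)=\chi\Rc_+(w)+(1-\chi)\Rc_-(w)+\rho_\delta\Delta(Z,Z)
 +\chi(1-\chi)\bigl((\Lambda^2\Delta)(\gamma,\gamma)-|\Delta Z|^2\bigr)+O(\delta)\;,
\]
which is positive for small $\delta$. For $|t|\ge\delta$ we have
$h_\delta=h+O(\delta)$ in $C^2$, so a fixed cutoff function in $t$ joins
$h_\delta$ to $h$. All choices depend on $t$ only.
\end{proof}

\begin{prop}[after \cite{HLY}]\label{prop:HLY}
Let $\theta_t$ be a smooth compact family of equivariant maps $S(V)\to G$. Then
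the $\Sigma_{\theta_t}$ carry invariant metrics $g_t$ with $\sec>0$ that depend
smoothly on $t$. If $\theta_t\equiv1$, then $g_t$ can be deformed to a round
metric through metrics with $\sec>0$.
\end{prop}

\begin{proof}
All constants below are uniform in $t$, which we suppress. Over each of two
discs $(B,g_B)$ we use a metric
\[
 g_B+r^2Q(\omega,\omega)\;,\qquad r^{-2}=\eps^{-2}-2\psi\;,
\]
where the connection $\omega$ and the function $\psi$ on $B$ are
$\star$-invariant and $\psi|_{\partial B}=0$. Split a decomposable bivector as
$w=\alpha+\beta+\gamma$ into horizontal, mixed and vertical parts. For small
$\eps$,
\begin{equation}\label{eq:KK}
 \Rc(w)=\Rc_B(\alpha)
 -r^2\bigl\langle(\Hess\psi+3r^2d\psi\otimes d\psi)\beta,\beta\bigr\rangle
 +\bigl(r^{-2}-r^4|d\psi|^2\bigr)|\gamma|^2+E\;.
\end{equation}
Here $E=0$ if $\omega$ is flat. In general
\[
 |E|\le C\bigl(r^2|\alpha|^2+r^2|\beta|^2+r|\alpha||\beta|+|\alpha||\gamma|
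 +r|\beta||\gamma|\bigr)\;,
\]
where $C$ depends only on the curvature $\Omega$ of $\omega$ and on
$\nabla\Omega$. This is read off from the components of the curvature tensor
in \cite[Section~3.1]{HLY}. The only term not visibly of this form is a multiple
of $\sum\epsilon_{abc}\Omega^c_{ij}\beta_{ia}\beta_{jb}$. It is
$O(|\alpha||\gamma|)$ by the Pl\"ucker relation
$\beta_{ia}\beta_{jb}-\beta_{ja}\beta_{ib}=\alpha_{ij}\gamma_{ab}$.

\emph{The southern disc} is a cap of radius $\pi/3$ in the unit sphere, with
boundary of radius $s_0=\sqrt3/2$. Use a radial cutoff function to interpolate
between the product connections of the two trivialisations, so that $\omega$
is the northern one near the boundary. Put $\psi=\Lambda(2\cos\varrho-1)$, where
$\varrho$ is the distance from the centre. Then $\Hess\psi\le-\Lambda g_B$. As
$\eps\to0$, the right side of \eqref{eq:KK} is at least
\[
 |\alpha|^2+(\Lambda-C)|r\beta|^2+|\gamma/r|^2-C|\alpha||r\beta|
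 -o(1)\bigl(|\alpha|^2+|r\beta|^2+|\gamma/r|^2\bigr)\;.
\]
Fix $\Lambda>C+C^2$. Then $\sec>0$ for small $\eps$.

\emph{The northern disc} is the ball $s=|x|\le s_0$ in $V$, with the product
connection and
\[
 g_B=F^{-2}ds^2+s^2g_{S(V)}\;,\qquad F=(1+Ms^2)^{-1}\;.
\]
Its radial curvature is $2MF^3$, and its tangential curvature is at least $MF$.
Let $\psi$ be the radial function with outward unit derivative
$\Psi=As/\sqrt{s^2+\delta^2}$. Then $\Hess\psi$ has radial eigenvalue $\Psi'F$
and tangential eigenvalue $\Psi F/s$, and $s^2\Psi'\le A\delta$.

A vector orthogonal to the star orbit has the form $X+LX$, with $X$ horizontal
and $LX$ vertical. Here $L$ annihilates the unit radial vector $\nu$, and
$|L|\le2s/r$. Consider a plane of such vectors, and write
$\alpha=\nu\wedge Z+\alpha'\ne0$. The radial and tangential parts of $r\beta$
have squared norms at most $4s^2|Z|^2$ and $8s^2|\alpha'|^2$. So \eqref{eq:KK}
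gives
\[
 \Rc(w)\ge\bigl(2MF^3-4A\delta F-12r^2A^2\bigr)|Z|^2+F(M-8A)|\alpha'|^2\;.
\]
Choose $A=4\Lambda$, then $M=9A$, then $\delta\le s_0$ with
$4A\delta\le MF(s_0)^2$, and finally $\eps$ small. The right side is then
positive.

By O'Neill's formula both star quotients have $\sec>0$. Upstairs, both boundary
metrics equal $s_0^2g_{S(V)}+\eps^2Q$ in the northern trivialisation. The sum of
the second fundamental forms is block diagonal. Its horizontal block is
positive, since both discs are strictly convex. Its vertical block is
$\eps^2(\Psi(s_0)-\sqrt3\Lambda)>0$. The second fundamental forms of the
quotients are restrictions of these, so Lemma~\ref{lem:glue} applies.

If $\theta\equiv1$, then $\omega$ is flat on both discs. Replace $\psi$ by
$\lambda\psi$ and let $\lambda$ decrease to $0$; afterwards let $\eps$ increase
to $\infty$. By \eqref{eq:KK}, planes orthogonal to the star orbits stay
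positively curved, because $\alpha\ne0$ for them. For the same reason $\Delta$
stays positive. By Lemma~\ref{lem:glue} we arrive at a rotationally symmetric
metric with $\sec>0$. After scaling, linear interpolation of the warping
function joins it to the round metric.
\end{proof}

\subsection{A sphere and a loop}

\begin{prop}\label{prop:values}
\textup{(i)} The standard $S^7$ has a metric $h$ with $\sec>0$ and
$\bar\mu(S^7,h)=\pm1$.

\textup{(ii)} There is a smooth loop $(g_t)_{t\in\R/\Z}$ of metrics on $S^6$
with $\sec>0$, in the path component of a round metric, such that
\[
 \bar\mu(S^1\times S^6,L^2dt^2+g_t)=\pm2
\]
for all large $L$ and both spin structures.
\end{prop}

\begin{proof}
(i) The manifold $\Sigma_{b^{28}}$ is diffeomorphic to $S^7$, and it
equivariantly bounds the boundary connected sum of $28$ copies of $W_1$. Apply
Proposition~\ref{prop:HLY}, Proposition~\ref{prop:cheeger} with $\eps=0$,
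and~\eqref{eq:W1}.

(ii) At the two fixed points of $S(V_7)$ the map $b$ takes central values. So
$b^2$ is equivariantly homotopic to a map $\theta$ that equals $1$ near both
points. Identify their complement with $(0,1)\times S(V_6)$. Then $\theta$
becomes a $1$-periodic family $\theta_t\colon S(V_6)\to G$ with
$\theta_0\equiv1$. Let $N\to\R/28\Z$ be the bundle with fibres
$\Sigma_{\theta_t}$, and give the fibres the metrics of
Proposition~\ref{prop:HLY}. These lie in the component of a round metric. The
monodromy is a $28$th power in $\pi_0\mathrm{Diff}^+(S^6)\cong\Theta_7$
(see~\cite{Cerf}), so the bundle is trivial.

The manifold $N$ arises from $S^1\times S(V_6\oplus\R)$ by cutting along $28$
disjoint cylinders $J\times S(V_6)$ and regluing by $\sigma_\theta$. Each
cylinder is part of the boundary of an equivariant disc $J\times D(V_6)$, and
the regluing extends by the identity over the rest of that boundary. Thus $N$
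is the equivariant connected sum of $S^1\times S^6$ with $28$ copies of
$\Sigma_{b^2}$, all oriented alike. It bounds the boundary connected sum $W$ of
$S^1\times D^7$ and $56$ copies of $W_1$. Both spin structures extend over $W$,
and $\mu(W)=\pm2$.

Choose an invariant horizontal distribution on $N$, and scale the base circle
by $L$. The resulting metric has $\sec\ge-C/L$, while planes tangent to the
fibres have curvature at least some $c>0$. Orbits have codimension at least $3$
in the fibres. So Proposition~\ref{prop:cheeger} applies for large $L$, and gives
$\bar\mu=\pm2$. Finally, move the horizontal distribution linearly to that of a
trivialisation. For large $L$ this preserves positive scalar curvature.
Reparametrising the circle gives the claim.
\end{proof}

\section{Examples}\label{sec:ex}

In this section we deduce the results of the introduction from
Theorem~\ref{Thm:main}.

\subsection{Isolated singular points}

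\begin{proof}[Proof of Corollary~\ref{Cor:susp}]
Suppose that the suspension is a limit of $8$-manifolds with $\sec\ge-k^2$,
where $k>0$. The closed ball of radius $\rho$ about a pole is a topological
disc. Its boundary is $(\Sigma,\sin^2\!\rho\;h)$, with principal curvatures
$\cot\rho$. For small $\rho$, Theorem~\ref{Thm:main} applies after all distances
are multiplied by $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:isolated}]
Scale the metric of Proposition~\ref{prop:values}(i) so that $\sec\ge1$. Put
$X_7=(S^7,h)$, and let $X_n$ be the spherical suspension of $X_{n-1}$. Each
iterated space of directions of $X_n$ is a round sphere or one of the $X_m$, and
each $X_m$ is bi-Lipschitz to a round sphere. By Corollary~\ref{Cor:susp}, $X_8$
is not smoothable. As $X_{n-1}$ is a space of directions of $X_n$, Kapovitch's
theorem~\cite{Kap02} and induction show that no $X_n$ with $n\ge8$ is
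smoothable.
\end{proof}

\subsection{A singular circle}
Let $(g_t)_{t\in\R/\Z}$ be a loop of metrics on $S^6$, and let
$\lambda,\Lambda>0$. Write $S^8=(S^1\times D^7)\cup(D^2\times S^6)$, where $D^7$
has radial coordinate $r\le r_0=1/(12\Lambda)$. For $0<r\le r_0$ put
\begin{equation}\label{eq:edge}
 g=dr^2+(1-\Lambda r)^2\bigl(dt^2+\lambda^2r^2g_t\bigr)\;,
\end{equation}
and extend $g$ smoothly over $D^2\times S^6$. Let $X(g_t;\lambda,\Lambda)$ be the
metric completion. It is bi-Lipschitz to the round sphere, and singular only
along the circle $r=0$.

The next proof lets the cross-section of a cone vary slowly with $\log r$, a
device familiar from Ricci curvature~\cite{CN}.

\begin{lem}\label{lem:smooth}
Suppose that the loop $(g_t)$ can be contracted to a round metric through
metrics with $\sec>0$. Then $X(g_t;\lambda,\Lambda)$ is smoothable for all
sufficiently small $\lambda$ and all sufficiently large $\Lambda$.
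\end{lem}

\begin{proof}
Choose a smooth family $g_{t,\sigma}$ with $\sec\ge c>0$, such that
$g_{t,1}=g_t$ and $g_{t,0}$ is a fixed metric of curvature $1$. Below, $C$ and
the implied constants depend only on this family. We will choose in turn small
$\eps$ and $\lambda_1$, then $\lambda$, then $\Lambda$. The smoothing parameter
is $\delta\to0$.

There are $R=R(\eps)$ and functions $\sigma(r)$, equal to $0$ for $r\le\delta$
and to $1$ for $r\ge R\delta$, with $|r\sigma'|+|r^2\sigma''|\le\eps$. Assume that
$\lambda\sqrt R\le\lambda_1$. Let $F$ be smooth, increasing and concave, with
$F(x)=x$ near $0$ and $F(x)=\lambda_1\sqrt x+\lambda x$ for $x\ge1$. Let $A$ be
smooth and convex, with $A=0$ near $0$ and $A'=1$ on $[1,\infty)$. Put
\[
 g^\delta=dr^2+a^2dt^2+f^2g_{t,\sigma(r)}\;,\qquad
 a=1-\Lambda\delta A(r/\delta)\;,\qquad f=a\,\delta F(r/\delta)\;.
\]
This metric closes up smoothly at $r=0$. For $r\le\delta$ it is a doubly warped
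product in which $a$ is concave and non-increasing, and $f$ is concave with
$0\le f'\le1$ once $\delta$ is small. So $\sec\ge0$ there.

Now let $\delta\le r\le r_0$, and let $\chi$ be the indicator function of
$[\delta,R\delta]$. Then $a'=-\Lambda$, $\frac12\le a\le1$, and
\[
 f\le2\lambda_1r\;,\qquad\frac1{3r}\le\frac{f'}f\le\frac1r\;,\qquad
 -\frac{f''}f\ge\frac\Lambda r+\frac\chi{8r^2}\;.
\]
The shape operators of the $6$-spheres in the directions $e_r=\partial_r$ and
$e_t=a^{-1}\partial_t$ are $S_r=f'/f+P$ and $S_t=T/a$. Here $P$ and $T$ are
$\frac12\hat g^{-1}\partial_r\hat g$ and $\frac12\hat g^{-1}\partial_t\hat g$ for
$\hat g=g_{t,\sigma(r)}$. We have $T=O(1)$, while $P$ and $\partial_rT$ are
$O(\eps\chi/r)$ and $\partial_rP=O(\eps\chi/r^2)$. For $u,v\in\{e_r,e_t\}$ and
$X,Y$ tangent to the spheres,
\[
 \langle R(X,u)v,Y\rangle
 =-\bigl\langle(\partial_uS_v+S_uS_v-S_{\nabla_uv})X,Y\bigr\rangle\;.
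\]
For small $\eps$, the three operators that occur here satisfy
\begin{align*}
 (e_r,e_r)&:&-\tfrac{f''}f-2\tfrac{f'}fP-\partial_rP-P^2
   &\ge\tfrac\Lambda r+\tfrac\chi{16r^2}\;,\\
 (e_t,e_t)&:&\tfrac\Lambda aS_r-a^{-2}(\partial_tT+T^2)&\ge\tfrac\Lambda{4r}-C\;,\\
 (e_r,e_t)&:&-\partial_r(T/a)-S_rT/a&=O(1/r)\;.
\end{align*}
By the Gauss equation, planes tangent to the spheres have curvature at least
$c/f^2-C/r^2$, which is at least $c/(2f^2)$ for small $\lambda_1$. The Codazzi
terms are $O(1/f)$ in the direction $e_t$ and $O(\eps\chi/(rf))$ in the direction
$e_r$. The components $\langle R(e_r,e_t)X,Y\rangle$ are given by
$[S_r,S_t]=O(1/r)$. All other components vanish. Write a decomposable bivector as
$w=\alpha\,e_t\wedge e_r+e_t\wedge X+e_r\wedge Y+\gamma$. Then
\begin{align*}
 \Rc(w)\ge{}&\Bigl(\frac\Lambda{4r}-C\Bigr)|X|^2
 +\Bigl(\frac\Lambda r+\frac\chi{16r^2}\Bigr)|Y|^2+\frac c{2f^2}|\gamma|^2
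 -\frac Cr|X||Y|\\
 &-\frac Cf\Bigl(|X|+\frac{\eps\chi}r|Y|+|\alpha|\Bigr)|\gamma|\;.
\end{align*}
By Young's inequality, the last line is at least
$-\frac c{2f^2}|\gamma|^2-C'(|X|^2+\eps^2\chi r^{-2}|Y|^2+\alpha^2)$. For small
$\eps$ and large $\Lambda$ we obtain $\sec\ge-C''$, independently of $\delta$.

As $\delta\to0$, the metrics $g^\delta$ converge smoothly to \eqref{eq:edge} on
compact subsets of $\{r>0\}$. A cutoff on $[r_0/2,r_0]$ therefore extends them to
closed manifolds with a common lower curvature bound. To compare distances, fix a
small $\rho$. In either metric, the part of a curve inside $\{r\le\sqrt\rho\}$ is
at least $1-O(\sqrt\rho)$ times as long as its projection to the $(t,r)$-plane,
and the spheres with $r\le\rho$ have diameter $O(\rho)$. A shortest path passes
between $r=\rho$ and $r=\sqrt\rho$ only $O(\rho^{-1/2})$ times. So the distance
functions differ by $O(\sqrt\rho)+o(1)$ as $\delta\to0$, which proves
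Gromov--Hausdorff convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:local}]
Let $(g_t)$ be the loop of Proposition~\ref{prop:values}(ii). Cover $S^1$ by the
interiors of two closed arcs. For each arc, there is a loop that agrees with
$(g_t)$ on it and then returns along the same path. These two loops can be
contracted to a round metric within $\sec>0$. Choose $\lambda$ and $\Lambda$ so
that Lemma~\ref{lem:smooth} applies to both, and put $X=X(g_t;\lambda,\Lambda)$.
Near each point of the singular circle, $X$ is isometric to one of the two
smoothable spaces. Hence $X$ is locally smoothable, and it is an Alexandrov space
by the globalisation theorem~\cite{BGP}.

Suppose that $X$ is a limit of $8$-manifolds with $\sec\ge-k^2$, where $k>0$. The
tube $K=\{r\le\rho\}$ is homeomorphic to $S^1\times D^7$. Six principal curvatures
of its boundary are $1/\rho+O(1)$, and the seventh is $O(1)$. So for small $\rho$,
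Theorem~\ref{Thm:main} applies after rescaling by $k$. But the metric on
$\partial K$ is a multiple of $L^2dt^2+g_t$ with $L=1/(\lambda\rho)$. For small
$\rho$ it has $\bar\mu=\pm2$ for both spin structures, a contradiction.
\end{proof}

\section{Lifting Hypersurfaces}\label{sec:lift}

In this section the dimension $n$ is arbitrary. Let $(M_i,g_i)$ be closed
$n$-manifolds with $\sec\ge-1$ that converge to an $n$-dimensional space $X$. Let
$K\subset X$ be a compact domain, bounded by a smooth hypersurface $N$ near which
$X$ is a smooth Riemannian manifold with metric $g$. Let $h$ and $\II$ be the
first and second fundamental forms of $N$.

\begin{prop}\label{prop:lift}
For every $\delta>0$ and all large $i$, there are a compact smooth domain
$K_i\subset M_i$ and a diffeomorphism $j\colon N\to\partial K_i$ such that
\[
 \|j^*g_i-h\|_{C^0}<\delta\qquad\text{and}\qquad
 j^*\II_{\partial K_i}\ge\II-\delta h\;.
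\]
The domain $K_i$ is homotopy equivalent to $K$, and it is orientable if $K$ is.
\end{prop}

The lifting of concave functions goes back to Perelman and Kapovitch, see
\cite{Kap02,Kap07} and also \cite{LP}. Almost isometries of the regular part are
constructed in \cite{BGP,Yam}. We need both at once, with an almost sharp bound
on the Hessian, so we give a full proof.

\subsection{Convergence of gradients}
Realise the convergence by a metric on the disjoint union of $X$ and the $M_i$.
We write $f_i\to f$ if $f_i(x_i)\to f(x)$ whenever $x_i\to x$.

\begin{lem}\label{lem:grad}
Let $x_i\to x$, where $X$ is Riemannian near $x$. Let $f_i\to f$ and
$f_i'\to f'$ on balls of fixed radius about $x_i$. Assume that all these functions
are smooth, and that $\Hess f_i,\Hess f_i'\le Cg_i$. Then
$\langle df_i,df_i'\rangle(x_i)\to\langle df,df'\rangle(x)$.
\end{lem}

\begin{proof}
The sum $f_i+f_i'$ satisfies the same hypotheses, so it suffices to show
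$|df_i|(x_i)\to|df|(x)$. Let $\ell>0$ be small. Along the geodesic of length
$\ell$ that leaves $x_i$ in the direction $-\nabla f_i$, the function $f_i$ drops
by at least $\ell|df_i|-C\ell^2/2$. Its endpoints subconverge to a point within
distance $\ell$ of $x$. Hence $\limsup|df_i|\le|df|+O(\ell)$.

Conversely, take $y$ at distance $\ell$ from $x$ with
$f(y)\ge f(x)+\ell|df|-O(\ell^2)$, and let $y_i\to y$. Along a minimising geodesic
from $x_i$ to $y_i$, the function $f_i$ grows by at most
$\ell|df_i|+C\ell^2/2+o(1)$. Hence $\liminf|df_i|\ge|df|-O(\ell)$.
\end{proof}

\subsection{Almost isometries of a collar}
Let $u$ be the signed distance from $N$, positive in $K$, so that
$\II=-\Hess u|_{TN}$. Put $A_s=\{|u|<s\}$, and fix $c>0$ such that $A_{5c}$ is a
smooth collar. Let $\rho>0$ be small. For $q$ near $\bar A_{4c}$, the function
$w_q=\frac12d(q,\cdot)^2$ is smooth on $B(q,2\rho)$, and
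\begin{equation}\label{eq:wlow}
 \Hess w_q\ge(1-C\rho^2)g\;,
\end{equation}
with $C$ independent of $\rho$. Choose $q_i\to q$. By Hessian comparison and the
approximation theorem of Greene and Wu~\cite{GW}, there are smooth functions
$w_{q,i}\to w_q$ on $B(q_i,2\rho)$ with
\begin{equation}\label{eq:wup}
 \Hess w_{q,i}\le(1+2\rho^2)g_i\;.
\end{equation}

For $x\in\bar A_{4c}$, choose an orthonormal basis $e_a$ of $T_xX$ with
$du(e_a)=1/\sqrt n$, and put $q_a=\exp_x(-\rho e_a)$. Then $dw_{q_a}$ at $x$ is
$\rho$ times the dual basis. So $w=(w_{q_1},\dots,w_{q_n})$ is a chart near $x$, in
which
\begin{equation}\label{eq:pos}
 0<\partial u/\partial w_{q_a}<1/\rho\;.
\end{equation}
Cover $\bar A_{4c}$ by finitely many open sets $U^\alpha$, each relatively compact
in such a chart $w^\alpha$. Let $w_i^\alpha$ be the corresponding tuple of
functions on $M_i$, and put $F_i^\alpha=(w^\alpha)^{-1}\circ w_i^\alpha$.

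These maps move points by $o(1)$. By Lemma~\ref{lem:grad}, the Gram matrices of
the differentials of all the functions $w_{q,i}$ in use converge. Hence
$dF_i^\alpha$ is within $o(1)$ of a linear isometry, and
$dF_i^\alpha-dF_i^\beta\to0$ on overlaps. Embed the collar in a Euclidean space.
Average the $F_i^\alpha$ with weights $\chi^\alpha\circ F_i^\alpha$, where
$(\chi^\alpha)$ is a partition of unity, and project back to the collar. The
weights have bounded gradients. So the resulting map $F_i$ is within $o(1)$ of
each $F_i^\alpha$ in $C^1$.

The map $F_i$ is a local diffeomorphism that changes lengths by a factor $1+o(1)$.
Since $M_i$ is complete, short curves in a neighbourhood of $\bar A_{3c}$ can be
lifted. It follows that $A_{3c}$ lies in the image. If $F_i(x)=F_i(x')\in A_{3c}$,
a minimising geodesic from $x$ to $x'$ maps to a loop of length $o(1)$. This loop
contracts through short loops, and lifting the contraction gives $x=x'$. Thus
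$F_i\colon F_i^{-1}(A_{3c})\to A_{3c}$ is a diffeomorphism.

\subsection{Lifting the distance function}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Choose smooth functions $b^\alpha\colon U^\alpha\to[0,1]$ that equal $1$ outside
compact subsets of $U^\alpha$, and whose zero sets cover $\bar A_{4c}$. Put
$u^\alpha=u+\eps b^\alpha$. For small $\eps$, these functions are within $\rho$ of
$u$ in $C^2$ and still satisfy \eqref{eq:pos}. Write $u^\alpha=\Phi(w^\alpha)$, and
put $u_i^\alpha=\Phi(w_i^\alpha)=u^\alpha\circ F_i^\alpha$. In the difference
$\Hess u_i^\alpha-(F_i^\alpha)^*\Hess u^\alpha$ the second derivatives of $\Phi$
cancel. So \eqref{eq:wlow}--\eqref{eq:pos} give
\[
 \Hess u_i^\alpha-(F_i^\alpha)^*\Hess u^\alpha
 =\sum_a\partial_a\Phi\,\bigl(\Hess w_{q_a,i}-(F_i^\alpha)^*\Hess w_{q_a}\bigr)
 \le\bigl(C\rho+o(1)\bigr)g_i\;.
\]

Let $m$ be the convolution of the minimum function with a bump function supported
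in the cube $[-\eps/4,\eps/4]^l$, where $l$ is the number of charts. Then $m$ is
smooth and concave. Its partial derivatives are non-negative and sum to $1$, and
it does not depend on variables that exceed the minimum by more than $\eps/2$.
Near the boundary of $U^\alpha$, the function $u_i^\alpha$ exceeds the minimum by
$\eps-o(1)$. So $u_i=m((u_i^\alpha)_\alpha)$ is a well-defined smooth function on
$F_i^{-1}(A_{3c})$. Its differential is a convex combination of the $du_i^\alpha$,
and its Hessian is at most the same combination of the $\Hess u_i^\alpha$. For
large $i$ we get
\[
 \|u_i-u\circ F_i\|_{C^1}\le C\rho\;,\qquad
 \Hess u_i\le F_i^*\Hess u+C\rho\,g_i\;,
\]
with $C$ independent of $\rho$.

Hence $F_i$ maps $N_i=\{u_i=0\}$ to a graph over $N$ of $C^1$-norm $O(\rho)$. Let
$j\colon N\to N_i$ be the resulting diffeomorphism. Let $K_i$ consist of
$\{u_i\ge0\}$ and of those points outside $F_i^{-1}(A_{2c})$ that are close to
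$K$. This is a smooth domain with boundary $N_i$ and second fundamental form
$-\Hess u_i/|du_i|$. Both estimates follow once $\rho$ is small.

It remains to identify $K_i$. By the stability theorem~\cite{Kap07}, there are
homeomorphisms $\phi_i\colon X\to M_i$ that move points by $o(1)$. Put
$K^-=K\setminus A_c$, $K^+=K\cup\bar A_c$ and $K_i^+=K_i\cup F_i^{-1}(\bar A_{2c})$.
Then
\[
 \phi_i(K^-)\subset K_i\subset\phi_i(K^+)\subset K_i^+\;.
\]
The inclusions $K^-\subset K^+$ and $K_i\subset K_i^+$ only add collars. So all
three inclusions above are homotopy equivalences. If $K$ is orientable, then so is
$K^+$, and hence so is $K_i$.
\end{proof}

\section{The Dirac Operator on the Lifted Domain}\label{sec:dirac}

\subsection{A vanishing theorem}
The scalar curvature of $K_i$ may be negative. The mean curvature of its boundary
makes up for this.

\begin{prop}\label{prop:van}
Let $W$ be a compact connected spin $8$-manifold with $\sec\ge-1$. Assume that its
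boundary is non-empty, and has positive scalar curvature and mean curvature
$H=\sum\kappa_a\ge8$. Then $\ind D_W^+=0$.
\end{prop}

\begin{proof}
The Dirac operator on the boundary is invertible. So the kernel and cokernel of
$D_W^+$ both consist of harmonic spinors $\psi$ that satisfy the APS condition.
For such a spinor, the Lichnerowicz formula with boundary terms~\cite{BB} gives
\[
 \int_W\Bigl(|\nabla\psi|^2+\frac{\scal}4|\psi|^2\Bigr)
 +\frac12\int_{\partial W}H|\psi|^2\le0\;.
\]
Put $f=|\psi|$. By Kato's inequality and $\scal\ge-56$,
\begin{equation}\label{eq:upper}
 \int_W|df|^2+4\int_{\partial W}f^2\le14\int_Wf^2\;.
\end{equation}

Let $d$ be the distance from $\partial W$. Since $\Ric\ge-7$ and $H\ge8$, the
Riccati inequality gives $\tr\Hess d\le-8$ in the sense of distributions,
see~\cite{Kasue}. Testing against $f^2$, we obtain
\[
 8\int_Wf^2\le\int_{\partial W}f^2+2\int_Wf|df|\;.
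\]
Multiply by $4$ and use $8f|df|\le|df|^2+16f^2$. This gives
\[
 16\int_Wf^2\le\int_W|df|^2+4\int_{\partial W}f^2\;.
\]
Comparing with \eqref{eq:upper}, we find $f=0$.
\end{proof}

\subsection{A proof of Theorem~\ref{Thm:main}}
For a symmetric endomorphism $S$, put $\sigma_1(S)=\tr S$ and
$\sigma_2(S)=(\tr S)^2-|S|^2$. In terms of eigenvalues,
$\sigma_2=\sum_{a\ne b}\kappa_a\kappa_b$. If $\sigma_1(S)$ and $\sigma_2(S)$ are
positive, then $S<\tr S$. The derivative of $\sigma_2$ at $S$ in a positive
semidefinite direction $P$ is then $2\tr((\tr S-S)P)\ge0$. Hence both $\sigma_1$
and $\sigma_2$ can only grow when a positive semidefinite endomorphism is added to
$S$.

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
In an $8$-manifold with $\sec\ge-1$, the Gauss equation shows that a hypersurface
has $\scal\ge\sigma_2-42$. The Riemannian part of $X$ has $\sec\ge-1$, so
$\scal(h)>0$.

Apply Proposition~\ref{prop:lift} with $\delta$ small, and put $h'=j^*g_i$. With
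respect to $h'$, the form $\II-\delta h$ still has $\sigma_1>8$ and $\sigma_2>42$.
By the monotonicity just noted, the same holds for $j^*\II_{\partial K_i}$. Thus
$h'$ has positive scalar curvature, and $\partial K_i$ has mean curvature greater
than $8$.

The manifold $K_i$ is orientable and homotopy equivalent to $K$. Since
$H^2(K_i;\Z/2)=0$, it is spin, and we give $N$ the induced spin structure. Since
$H^4(K_i;\R)=0$, we have $\mu(K_i)=0$. Proposition~\ref{prop:van}, applied to each
component, gives $\ind D_{K_i}^+=0$. By Propositions~\ref{prop:C0}
and~\ref{prop:aps},
\[
 \bar\mu(N,h)=\bar\mu(N,h')=\mu(K_i)-\ind D_{K_i}^+=0\;.\qedhere
\]
\end{proof}

\end{document}
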